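\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setlist[itemize]{leftmargin=2.5em}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
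\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Eu}{Eu}

\title{Riemann's problem for $A$-hypergeometric local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the hypergeometric local systems of Gel'fand, Kapranov and Zelevinsky by their ramification in codimension one. Let $V$ be a local system of rank $r$ on the complement of a hypersurface in $\C^N$ which is homogeneous, with a very general character, under a $d$-dimensional torus containing the scalars. We show that the singular divisor of $V$, counted with its natural multiplicities, has degree at least $dr$, and that the irreducible local systems attaining the bound are exactly the hypergeometric ones. As a consequence, for every configuration $A$ and generic parameters, the $A$-hypergeometric local system is determined by its homogeneity and its local monodromies along the principal $A$-determinant.
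\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivations}
Riemann \cite{Rie} recovered the hypergeometric function of Gauss from the number of its branches and their behavior around three points. Levelt \cite{Lev} did the same for ${}_nF_{n-1}$, and Katz \cite{Katz} later gave a complete theory of the local systems on the line which are determined by their local monodromies.

The corresponding question in several variables is known as \emph{Riemann's problem}: can a hypergeometric function be recognized from its branching along the components of its singular divisor? Picard \cite{Pic} answered it for Appell's $F_1$ in 1881. Terada \cite{Ter} treated Lauricella's $F_D$, and Kato \cite{Kato} treated Appell's $F_4$. Haraoka and Ueno \cite{HU} and Haraoka and Kikukawa \cite{HK} recast the question as one of rigidity of monodromy representations, and studied it for Appell's functions by means of presentations of the fundamental groups involved.

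All of these functions belong to the class of $A$-hypergeometric functions of Gel'fand, Kapranov and Zelevinsky \cite{GKZ89,GKZ90}. For a general configuration $A$ the singular divisor is the principal $A$-determinant. It is highly singular, and the fundamental group of its complement is poorly understood (cf.\ the discussion in \cite{Beu}). The closest general result is due to Loeser and Sabbah \cite{LS}; see also \cite{GL}. They characterized irreducible hypergeometric $D$-modules on a torus by having Euler characteristic one. This invariant depends on the singularities in every codimension, whereas Riemann's problem supplies information in codimension one only. To our knowledge, the problem has remained open for general $A$.

\subsection{Statements of main results}
We solve Riemann's problem for every $A$ and generic parameters. It turns out that the singular divisor, the rank and the local exponents need not be prescribed at all. They are forced by a single numerical condition.

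Let $A=\{A_1,\ldots,A_N\}$ be a subset of $\Z^d$ which generates $\Z^d$ and lies on an affine hyperplane missing the origin. It defines an action of $T=(\C^*)^d$ on $\C^N$. For $\beta\in\C^d$, let $\HH_A(\beta)$ be the local system of solutions of the $A$-hypergeometric system. We call $\beta$ \emph{very general} if $1,\beta_1,\ldots,\beta_d$ are linearly independent over $\Q$.

Let $V$ be a local system on a dense Zariski open subset of $\C^N$. For a prime divisor $D=\{h_D=0\}$, let $g_D$ be the local monodromy of $V$ at a general point of $D$. We put
\begin{equation}\label{eq:disc}
\Delta_V=\prod_D h_D^{\,\rk(g_D-1)},\qquad \delta(V)=\deg\Delta_V .
\end{equation}
We say that $V$ is \emph{homogeneous of degree $\beta$} if $\{\Delta_V=0\}$ is $T$-stable and $V$ has the scalar monodromy of $t^\beta$ along the orbits of $T$.

\begin{theorem}[={\bf Proposition}~\ref{prop:ineq} and {\bf Theorem}~\ref{thm:main}]\label{thm:A}
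Let $\beta$ be very general and let $V$ be homogeneous of degree $\beta$. Then
\[
\delta(V)\ge d\cdot\rk V .
\]
If $V$ is irreducible and $\Delta_V$ involves all the variables, then equality holds if and only if $V\simeq c^*\HH_A(\beta)$ for some rescaling of the coordinates $c\in(\C^*)^N$.
\end{theorem}

If $\Delta_V$ omits some variables, then $V$ is pulled back from a smaller coordinate space, and the theorem applies to the corresponding subset of $A$.

\begin{theorem}[={\bf Theorem}~\ref{thm:rigid}]\label{thm:B}
There is a finite set $\Sigma\subset\Z^d\setminus\{0\}$, depending only on $A$, with the following property. If $\langle n,\beta\rangle\notin\Z$ for all $n\in\Sigma$, then every local system which is homogeneous of degree $\beta$ and has the same rank and the same numbers $\rk(g_D-1)$ as $\HH_A(\beta)$ is isomorphic to $\HH_A(\beta)$.
\end{theorem}

Corollary \ref{cor:horn} restates this in the classical variables of Appell, Lauricella and Horn, where the homogeneity hypothesis disappears.

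The inequality is proved by degenerating $V$ to a vertex of the Newton polytope of $\Delta_V$. In the case of equality, we must show that the Fourier transform of $V$ lives on a single $T$-orbit. If the Fourier transform vanishes on the coordinate hyperplanes, this is a computation of Euler characteristics of hyperplane sections in a torus, which we carry out with formulas of Aluffi \cite{Alu} and of Maxim, Rodriguez, Wang and Wu \cite{MRWW}. We reduce to that case by applying Katz's middle convolution in each variable. The main difficulty is to prove that the convolution creates no new singular divisor. This is done in Appendix \ref{app}.

\begin{remark}
Theorem \ref{thm:A} fails for some special $\beta$ (Example \ref{ex:special}). In Theorem \ref{thm:B} we do not determine $\Sigma$, and we make no claim about the excluded parameters.
\end{remark}

All varieties and local systems in this paper are complex.

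\section{Preliminaries}
\subsection{Limits of local systems}\label{ss:limits}
We use the following conventions.
\begin{itemize}
\item A \emph{local system on $\C^m$} means a local system on a dense Zariski open subset, up to shrinking that subset. The number $\rk(g_D-1)$ is its \emph{drop} along $D$. The polynomial $\Delta_V$ in \eqref{eq:disc} is defined up to a constant, and $V$ extends to $\{\Delta_V\ne0\}$.
\item The product of the $\Delta_W$ over the composition factors $W$ of $V$ divides $\Delta_V$.
\item For $v\in\R^m$ we write $|v|=\sum v_k$. We put $\one=(1,\ldots,1)$.
\item A weight $\omega\in\Q^m$ \emph{selects} the face of a polytope on which it is minimal. The corresponding initial form of a polynomial $\Delta$ is $\ini_\omega\Delta$.
\end{itemize}

For small $\epsilon>0$, the map $z\mapsto\epsilon^\omega z$ sends any given compact subset of $U_\omega=\{z\in(\C^*)^m:\ini_\omega\Delta_V\ne0\}$ into $\{\Delta_V\ne0\}$. Pulling back $V$ defines a local system $V_\omega$ on $U_\omega$, the \emph{limit} of $V$. This is the topological counterpart of a Gr\"obner deformation \cite{SST}.

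Suppose that $\omega$ selects a vertex $e$ of the Newton polytope of $\Delta_V$. Then $V_\omega$ is given by commuting operators $g_1(e),\ldots,g_m(e)$. They depend only on $e$, because the region where the term $z^e$ dominates the sum of the absolute values of the other terms is logarithmically convex.

\begin{definition}
The \emph{sheets} of $V$ at $e$ are the joint eigenvalues $\gamma\in(\C^*)^m$ of the $g_k(e)$, counted with multiplicity. We regard them as characters of $\Z^m$ and put $\supp\gamma=\{k:\gamma_k\ne1\}$. A sheet is \emph{free} if the $\gamma_k$ with $k\in\supp\gamma$ are multiplicatively independent.
\end{definition}

The group $\gamma(\Z^m)$ has rank at most $\#\supp\gamma$, with equality exactly when $\gamma$ is free.

\begin{lemma}\label{lem:divide}
$\Delta_{V_\omega}$ divides $\ini_\omega\Delta_V$. In particular, $\rk(g_k(e)-1)\le e_k$.
\end{lemma}
\begin{proof}
Let $\ini_\omega\Delta_V$ vanish to order $q$ along a prime divisor, and take a small disc transversal to it at a general point. By Rouch\'e's theorem, the image of the disc under $z\mapsto\epsilon^\omega z$ contains $q$ zeros of $\Delta_V$. After a small translation, the monodromy around its boundary is a product of local monodromies whose drops add up to $q$. Now use $\rk(gg'-1)\le\rk(g-1)+\rk(g'-1)$.
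\end{proof}

\subsection{Additive local systems}
A \emph{$z_k$-line} is a general line parallel to the $k$-th axis. We write $g_{k,\infty}$ for the monodromy around a large circle on it.

\begin{definition}
$V$ is \emph{additive} if $\rk(g_{k,\infty}-1)=\deg_{z_k}\Delta_V$ for all $k$.
\end{definition}

The linear algebra below is familiar from Scott's inequality \cite{Sco}.

\begin{lemma}\label{lem:add}
Let $V$ be additive.
\begin{itemize}
\item[(a)] Let $g$ be the monodromy around the boundary of a disc on a $z_k$-line, and let $\Gamma$ be the monodromy group of the disc. Then $\rk(g-1)$ is the number of zeros of $\Delta_V$ in the disc. The group $\Gamma$ preserves $\im(g-1)$ and acts trivially on $\ker(g-1)$.
\item[(b)] Direct summands and limits of $V$ are additive, and $\Delta_{V_\omega}=\ini_\omega\Delta_V$. In particular, $\rk(g_k(e)-1)=e_k$.
\item[(c)] If the eigenvalue $1$ of $g_{k,\infty}$ is semisimple, then $V=V'\oplus V''$, where $V'$ and $V''$ have stalks $\im(g_{k,\infty}-1)$ and $\ker(g_{k,\infty}-1)$. The polynomial $\Delta_{V''}$ does not involve $z_k$.
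\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $q$ and $q'$ be the numbers of zeros inside and outside the disc. Then $g_{k,\infty}=gg'$ with $\rk(g-1)\le q$ and $\rk(g'-1)\le q'$, so both are equalities. The space $\sum_{h\in\Gamma}\im(h-1)$ has dimension at most $q$ and contains $\im(g-1)$, so the two coincide. In the same way $V^\Gamma=\ker(g-1)$.

(b) The inequality $\rk(g_{k,\infty}-1)\le\deg_{z_k}\Delta$ always holds, and both sides are additive in direct sums. For limits, repeat the proof of Lemma \ref{lem:divide} with small and large discs on coordinate lines, and apply (a).

(c) Apply (a) to a large disc. The group $\Gamma$ is then normal in the monodromy group of $V$, since it comes from the general fiber of a projection. Hence $\sum_{h\in\Gamma}\im(h-1)$ and $V^\Gamma$ are local subsystems. They are complementary by hypothesis.
\end{proof}

If we give very general values to some of the variables, the restriction of an additive $V$ is additive, and its polynomial \eqref{eq:disc} is the restriction of $\Delta_V$.

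\subsection{Fourier transforms and $A$-hypergeometric systems}\label{ss:gkz}
Let $a_1,\ldots,a_N$ be the coordinates on $\C^N$ and $y_1,\ldots,y_N$ the dual coordinates. We identify $T$ with its image in $(\C^*)^N$. Its cocharacter lattice $\Lambda\subset\Z^N$ has rank $d$ and contains $\one$. The parameter $\beta$ defines a character
\[
\kappa\colon\Lambda\to\C^*,\qquad \bigl(\langle n,A_k\rangle\bigr)_k\mapsto \exp\bigl(2\pi\sqrt{-1}\,\langle n,\beta\rangle\bigr),
\]
which is injective if and only if $\beta$ is very general. Every sheet of a homogeneous local system restricts to $\kappa$ on $\Lambda$.

We write $\IC(V)$ for the intermediate extension of $V$, and $\chi(K)$ for the stalkwise Euler characteristic of a constructible complex $K$. Integrals are taken with respect to the Euler characteristic. We need the following standard properties of the Fourier--Sato transform $\FF$; see \cite{Bry} and \cite[\S3.7, \S9.7 and \S10.3]{KS}.
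\begin{itemize}
\item[(F1)] Suitably shifted, $\FF$ is an equivalence between the categories of monodromic perverse sheaves on $\C^N$ and on its dual. It is compatible with linear changes of coordinates in families. Hence it preserves homogeneity, where $T$ acts contragrediently on the dual.
\item[(F2)] Let $\pi_i$ be the projection forgetting $a_i$, and let $\iota$ be the inclusion of $\{y_i=0\}$. Up to shifts, $\FF$ takes $\pi_i^*$ to $\iota_*$ and $R\pi_{i!}$ to $\iota^*$.
\item[(F3)] If $K=\FF P$, then, with a sign depending only on $N$,
\[
\chi(P)(a)=\pm\Bigl(\int_{a\cdot y=0}\chi(K)-\int_{a\cdot y=1}\chi(K)\Bigr).
\]
\end{itemize}

The $A$-hypergeometric system consists of the equations
\[
\partial^{v}F=\partial^{v'}F\quad\Bigl(\sum v_kA_k=\sum v'_kA_k\Bigr),\qquad \sum_kA_k\,a_k\partial_kF=\beta F .
\]
For $B\subset A$, let $\nabla_B$ be the $B$-discriminantal variety. When it is a hypersurface, its equation involves exactly the variables indexed by $B$. The zero set of the principal $A$-determinant $E_A$ is the union of those $\nabla_B$ which are hypersurfaces, where $B$ runs over the faces of $A$ \cite[Ch.~10, Theorem 1.2]{GKZ94}. The parameter $\beta$ is \emph{nonresonant} if $\kappa$ is nontrivial on the primitive normal of each facet of the cone over $A$. For such $\beta$ the following facts are known.
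\begin{itemize}
\item[(H1)] $\HH_A(\beta)$ is irreducible, and its rank is the normalized volume $\vol(A)$. The system is regular holonomic, and its solution complex is a shift of $\IC(\HH_A(\beta))$. The Fourier transform of the latter is, up to shift, the extension by zero of the homogeneous rank one local system on the orbit $T\cdot\one$. See \cite{GKZ90,Ado,Hot,SW09}.
\item[(H2)] $\Delta_{\HH_A(\beta)}$ and $E_A$ have the same zero set. This follows from (H1) and the description of the characteristic variety in \cite{GKZ89,SW08}.
\item[(H3)] If $\nabla_A$ is a hypersurface, the local monodromy along it has drop one and determinant $(-1)^{d-1}\kappa(\one)$. This is the Picard--Lefschetz formula for the Euler integrals of \cite{GKZ90}. Indeed, at a general point of $\nabla_A$, the hypersurface $\sum a_kt^{A_k}=0$ in the $(d-1)$-dimensional torus $T/\C^*$ has a single node and is nondegenerate at infinity.
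\end{itemize}

\begin{example}[Aomoto--Gel'fand systems]\label{ex:AG}
Let $\C^N$ be the space of $p\times q$ matrices, and let $T$ rescale the rows and the columns. Then $d=p+q-1$, $\vol(A)=\binom{p+q-2}{p-1}$, and $E_A$ is the product of all minors. Its degree is
\[
\sum_k k\binom pk\binom qk=(p+q-1)\binom{p+q-2}{p-1}.
\]
The case $p=2$ is Lauricella's $F_D$. The case $p=q=3$ is the system $E(3,6)$, for which the identity reads $9+18+3=5\cdot6$.
\end{example}

\section{A characterization of $A$-hypergeometric local systems}
Unless stated otherwise, in this section
\begin{center}
{\it $\kappa$ is injective and $V$ is homogeneous with character $\kappa$, of rank $r$.}
\end{center}
Limits and subquotients of $V$ are again homogeneous with character $\kappa$.

\subsection{Extremal local systems}
\begin{proposition}\label{prop:ineq}
We have $\delta(V)\ge dr$.
\end{proposition}
\begin{proof}
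Since $\one\in\Lambda$, the polynomial $\Delta_V$ is homogeneous. Let $e$ be a vertex of its Newton polytope. Each sheet is injective on $\Lambda$, so its support has at least $d$ elements. By Lemma \ref{lem:divide},
\begin{equation}\label{eq:chain}
\delta(V)=|e|\ge\sum_k\rk(g_k(e)-1)\ge\sum_\gamma\#\supp\gamma\ge dr. \qedhere
\end{equation}
\end{proof}

\begin{definition}
$V$ is \emph{extremal} if $\delta(V)=dr$. It is \emph{full} if $\Delta_V$ involves all the variables.
\end{definition}

\begin{lemma}\label{lem:ext}
Let $V$ be extremal.
\begin{itemize}
\item[(a)] At every vertex $e$, all sheets are free with support of size $d$. The eigenvalue $1$ of $g_k(e)$ is semisimple, and $\rk(g_k(e)-1)=e_k$. In particular, $V$ is additive.
\item[(b)] Limits and composition factors of $V$ are extremal, and $\Delta_V$ is the product of the $\Delta_W$ over the composition factors $W$.
\item[(c)] If $V$ is irreducible, then $\deg_{a_k}\Delta_V\in\{0,r\}$ for each $k$.
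\item[(d)] Let $V$ be irreducible, and let $B$ be the set of variables occurring in $\Delta_V$. If $\Delta_V$ is homogeneous for a weight $\omega\in\Z^N$, then $\omega$ agrees on $B$ with an element of $\Lambda_\Q$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) expresses equality in \eqref{eq:chain}. For additivity, note that $g_k(e)$ is conjugate to $g_{k,\infty}$ when $e_k$ is maximal. Part (b) follows from Proposition \ref{prop:ineq} and the divisibilities in \S\ref{ss:limits}. Part (c) follows from Lemma \ref{lem:add}(c).

For (d), we may assume $\omega\notin\Lambda_\Q$. The loop defined by $\omega$ is central, so it acts by a scalar. Thus all sheets at $e$ have the same restriction to $\Lambda+\Z\omega$. This restriction has an image of rank $d$, so it kills an element $q\omega-n$ with $n\in\Lambda$ and $q\ne0$. Since the sheets are free, $q\omega-n$ vanishes on each of their supports. The restriction to $\Lambda+\Z\omega$ does not depend on $e$, and by (a) the supports of the sheets at all vertices cover $B$.
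\end{proof}

\subsection{Euler characteristics of hyperplane sections}
\begin{proposition}\label{prop:euler}
Let $V$ be irreducible and put $K=\FF\IC(V)$. Assume that $\chi(K)$ vanishes on the coordinate hyperplanes. Then $V$ is extremal if and only if the support of $K$ is the closure of a $T$-orbit.
\end{proposition}
\begin{proof}
The function $\chi(K)$ is invariant under scaling and vanishes at the origin. Its integral over any cone is therefore zero, and it descends to a function $\varphi$ on $\PP^{N-1}$. The function $(-1)^N\chi(\IC(V))$ has general value $r$. At a general point of a prime divisor its value is $r$ minus the drop. Hence its integral over a general line $\{a+xb:x\in\C\}$ is $r-\delta(V)$. By (F3) and Fubini's theorem,
\[
r=\pm\int_{a\cdot y=1}\chi(K),\qquad r-\delta(V)=\pm\int_{a\cdot y=1,\ b\cdot y=0}\chi(K),
\]
with the same sign. In terms of general hyperplanes $H_1,H_2\subset\PP^{N-1}$, this says
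\begin{equation}\label{eq:sections}
r=\pm\int_{\PP^{N-1}\setminus H_1}\varphi,\qquad r-\delta(V)=\pm\int_{H_2\setminus H_1}\varphi .
\end{equation}

The characteristic cycle of a perverse sheaf is effective. Thus
\[
\varphi=-\sum_Y m_Y(-1)^{\dim Y}\Eu_Y,\qquad m_Y>0 .
\]
Here the $Y$ are irreducible closed $T$-stable subvarieties of the torus of $\PP^{N-1}$, whose union is the projectivized support of $K$ in that torus, and $\Eu_Y$ is the local Euler obstruction extended by zero.

Let $\mathfrak X(Y)\subset\PP^{N-1}\times\PP^{N-1}$ be the closure of the set of pairs $(y,w)\in Y_{\mathrm{reg}}\times\C^{N-1}$ such that the invariant $1$-form $w$ vanishes on the tangent space of $Y$ at $y$. Write
\[
[\mathfrak X(Y)]=\sum_{k=0}^{\dim Y}v_k(Y)\,[\PP^k\times\PP^{N-1-k}].
\]
By \cite[Theorem 1.3]{MRWW}, the Chern--MacPherson class of $\Eu_Y$ is
\[
c_*(\Eu_Y)=\sum_k(-1)^{\dim Y-k}v_k(Y)\,[\PP^k].
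\]
We have $v_k(Y)\ge0$ and $v_{\dim Y}(Y)=\deg Y>0$. Since $Y$ is $T$-stable, $w$ lies in a fixed subspace of codimension $d-1$. Therefore $v_k(Y)=0$ for $k<d-1$.

Let $h$ be the hyperplane class. By Aluffi's formula (\cite{Alu}, \cite[\S2.3]{MRWW}), the integral of $\varphi$ over a general linear subspace of codimension $q$ is the degree of $(h/(1+h))^q\cap c_*(\varphi)$. The two integrals in \eqref{eq:sections} are thus obtained by capping with $1/(1+h)$ and $h/(1+h)^2$. This gives
\[
r=\sum_Ym_Y\sum_kv_k(Y),\qquad \delta(V)-r=\sum_Ym_Y\sum_kk\,v_k(Y),
\]
and hence
\[
\delta(V)-dr=\sum_Ym_Y\sum_{k\ge d-1}(k-d+1)\,v_k(Y).
\]
The right side vanishes if and only if every $Y$ has dimension $d-1$, that is, is an orbit. The support of the simple perverse sheaf $K$ is irreducible, and the result follows.
\end{proof}

\subsection{The case of equality}
\begin{theorem}\label{thm:main}
An irreducible full local system $V$ is extremal if and only if $V\simeq c^*\HH_A(\beta)$ for some $c\in(\C^*)^N$.
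\end{theorem}

We argue by induction on $N$. The induction hypothesis enters through the next statement, whose proof occupies Appendix \ref{app}.

\begin{proposition}\label{prop:key}
Assume Theorem \ref{thm:main} for all configurations with fewer than $N$ points. Let $V$ be irreducible, full and extremal. Let $i\ne j$, and restrict $V$ to a very general plane parallel to the $(a_i,a_j)$-plane. For any $\xi\in\C$, consider the torus
\[
|a_i|=\rho,\qquad |a_j-\xi|=\epsilon,
\]
where $\rho$ is large and $\epsilon$ is small depending on $\rho$. Then $(1,1)$ is not a joint eigenvalue of the two monodromies of $V$ on this torus.
\end{proposition}

\begin{lemma}\label{lem:push}
Under the same hypotheses, $\chi(R\pi_{i!}\IC(V))$ vanishes outside a closed subset of codimension at least two in $\C^{N-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:ext}, the drops on an $a_i$-line add up to $r$. So the function vanishes generically. Moreover $g_{i,\infty}-1$ is invertible, so the compactly supported cohomology of such a line is concentrated in one degree and is therefore zero.

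Every prime divisor of $\C^{N-1}$ involves some variable $a_j$. It is therefore enough to prove the vanishing after restriction to a very general $(a_i,a_j)$-plane. There $\IC(V)$ restricts to a shift of the intermediate extension $P$ of the restricted local system. The complex $R\pi_{i!}P$ has finite support. By Artin's vanishing theorem it lies in ${}^pD^{\ge0}$, so its stalks lie in degrees $\ge0$.

The stalk at $\xi$ is $H^*_c(\ell,P|_\ell)$, where $\ell=\{a_j=\xi\}$. The complex $P$ has cohomology sheaves in degrees $-2$ and $-1$ only, and the second has finite support. So the part of the stalk in degrees $\ge0$ is a quotient of $H^2_c(\ell,\mathcal H^{-2}P)$. Generically on $\ell$, the sheaf $\mathcal H^{-2}P$ is the space of invariants of the local monodromy around $\ell$, and $H^2_c$ is its space of coinvariants along $\ell$. This is zero by Proposition \ref{prop:key}.
\end{proof}

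\begin{proof}[Proof of Theorem \ref{thm:main}]
By (H1) and Proposition \ref{prop:euler}, $c^*\HH_A(\beta)$ is extremal. It is full by (H1) and (F2).

Conversely, let $V$ be irreducible, full and extremal, and put $K=\FF\IC(V)$. This is a simple perverse sheaf. By (F2), its support lies in no coordinate hyperplane. Fix $i$, let $\jmath$ be the inclusion of $\{y_i\ne0\}$, and let $\mathscr L_\lambda$ be the rank one local system with monodromy $\lambda$ around $y_i=0$. Put
\[
K'=\jmath_!(\jmath^*K\otimes\mathscr L_\lambda).
\]
For all but finitely many $\lambda$, the nearby cycles of $\jmath^*K\otimes\mathscr L_\lambda$ along $y_i=0$ have no unipotent part. Then $K'$ is an intermediate extension and hence is simple. It is homogeneous, and its character is injective for $\lambda$ outside a countable set. Fix such a $\lambda$.

We have $\chi(K')=\chi(K)-\chi(\iota_*\iota^*K)$. By (F2), (F3) and Lemma \ref{lem:push}, the functions $\chi(\FF^{-1}K')$ and $\chi(\IC(V))$ agree outside codimension two. Hence $\FF^{-1}K'=\IC(V')$ for an irreducible $V'$ of rank $r$ with $\Delta_{V'}=\Delta_V$. In particular $V'$ is again full and extremal.

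We perform this step for $i=1,\ldots,N$ in turn. The result is an irreducible extremal local system whose Fourier transform has the same support as $K$ and vanishes on all coordinate hyperplanes. By Proposition \ref{prop:euler}, this support is the closure of a $T$-orbit in $(\C^*)^N$. On a free orbit there is only one irreducible homogeneous local system with character $\kappa$. By (H1), $K$ is a translate of $\FF\IC(\HH_A(\beta))$.
\end{proof}

\begin{example}[Aomoto--Gel'fand systems continued]\label{ex:special}
Take $p=q=3$ in Example \ref{ex:AG}. For very general $\beta$, an irreducible full homogeneous local system with $\delta=5r$ must have rank $6$. After rescaling the entries, it is singular exactly along the $19$ minors, and it is the local system of $E(3,6)$.

Now take $p=q=2$, so that $d=3$ and $\vol(A)=2$. For $x,x'\notin\Z$, the rank one local system of $\det^x$ has $\delta=2$, and that of $a_{11}^{x'}\det^x$ has $\delta=3$. Both are homogeneous and full. So neither part of Theorem \ref{thm:A} holds for all $\beta$.
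\end{example}

\subsection{Rigidity}
We now drop the assumption that $\kappa$ is injective.

\begin{theorem}\label{thm:rigid}
There is a finite set $\Sigma\subset\Lambda\setminus\{0\}$ with the following property. If $\kappa(n)\ne1$ for all $n\in\Sigma$, then every homogeneous local system $V$ with character $\kappa$, rank $\vol(A)$ and $\Delta_V=\Delta_{\HH_A(\beta)}$ is isomorphic to $\HH_A(\beta)$.
\end{theorem}
\begin{proof}
Put $\HH=\HH_A(\beta)$ and $r=\vol(A)$. Suppose first that $\kappa$ is injective. Then $V$ is extremal, and $\deg_{a_k}\Delta_V=\deg_{a_k}\Delta_\HH=r$ for all $k$. By Lemma \ref{lem:ext}(b) and (c), every composition factor of $V$ is extremal and full. By Theorem \ref{thm:main}, each has rank $r$. Hence $V\simeq c^*\HH$ for some $c$, and it remains to show that $c\in T$.

By (H2), $c$ preserves the zero set of $E_A$, and therefore that of each initial form of $E_A$. Such an initial form is a product of powers of the $E_B$, where $B$ runs over the cells of the corresponding regular subdivision of $A$ \cite[Ch.~10, Theorem 1.12]{GKZ94}. Its components are discriminantal hypersurfaces with distinct sets of variables, so $c$ preserves each of them.

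Let $Z\subset A$ be a circuit with primitive relation $v$. Extend $Z$ to a set $B$ of $d+1$ points of rank $d$. Then $B$ is a cell of a regular subdivision, and $Z$ is a face of $B$. So $c$ preserves $\nabla_Z$, whose equation has the form $a^v=\text{const}$. Thus $c^v=1$.

The relations $v$ generate the lattice of all relations among the $A_k$. Indeed, for each prime $p$ some $d$ elements of $A$ form a basis of $\Z_{(p)}^d$, and the circuits formed with this basis generate the relations over $\Z_{(p)}$. Hence $c\in T$ and $V\simeq\HH$.

By (H1) and (F3), the polynomial $\Delta=\Delta_\HH$ is the same for all nonresonant $\beta$. Consider the set of $\kappa$ for which there are two non-isomorphic homogeneous local systems of rank $r$ with polynomial $\Delta$. The fundamental group of $\{\Delta\ne0\}$ is finitely presented, so this set is constructible by Chevalley's theorem. It contains no injective character. Write it as a finite union of irreducible locally closed sets. Each of them is covered by the countably many subgroups $\{\kappa(n)=1\}$ with $n\ne0$, and so lies in one of them. Let $\Sigma$ consist of these finitely many $n$ and the primitive facet normals.
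\end{proof}

To return to the classical variables, put $\overline T=(\C^*)^N/T$, and let $b_k\in\Z^N/\Lambda$ be the image of the $k$-th basis vector. Choose $\alpha\in\C^N$ with $\sum\alpha_kA_k=\beta$. Dividing the solutions by $a^\alpha$ gives a local system $\overline\HH$ on an open subset of $\overline T$. Let $X\supset\overline T$ be a toric variety whose fan contains the rays through the nonzero $b_k$.

\begin{corollary}\label{cor:horn}
Let $\beta$ be as in Theorem \ref{thm:rigid}. A local system of rank $\vol(A)$ on a dense open subset of $X$, whose local monodromy along each prime divisor of $X$ is conjugate to that of $\overline\HH$, is isomorphic to $\overline\HH$.
\end{corollary}
\begin{proof}
Pull it back to $(\C^*)^N$ and multiply by $a^\alpha$. The result is homogeneous of degree $\beta$. Its local monodromy along $a_k=0$ is determined by $\alpha_k$ and, if $b_k\ne0$, by the local monodromy along the ray of $b_k$. So it has the same local monodromies as $\HH_A(\beta)$, and Theorem \ref{thm:rigid} applies. The isomorphism descends because $T$ is connected.
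\end{proof}

\appendix
\section{A proof of Proposition \ref{prop:key}}\label{app}
Throughout this appendix we assume Theorem \ref{thm:main} for configurations with fewer than $N$ points.

If the leading coefficient of $\Delta_V$ in $a_i$ does not vanish at $a_j=\xi$, the circle $|a_i|=\rho$ encloses all the zeros. Its monodromy is then $g_{i,\infty}$, which does not have the eigenvalue $1$. We may therefore assume that $\xi$ comes from a prime factor $h$ of this leading coefficient. We use the following notation.
\begin{itemize}
\item $D=\{h=0\}$, $S$ is the set of variables occurring in $h$, and $O$ is its complement. Thus $j\in S$ and $i\in O$.
\item $\Lambda_0=\{n\in\Lambda:n_k=0\text{ for }k\in S\}\subset\Z^O$, and $s$ is its rank.
\item $u=a_j-\xi$, and $E$ is the affine space with coordinates $u$ and $(a_k)_{k\in O}$ obtained by fixing the given very general values of $a_k$ for $k\in S\setminus\{j\}$.
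\item $W$ denotes $V$ or a composition factor of a limit of $V$. All of these are extremal, and there are countably many up to isomorphism. So $W|_E$ is additive, with polynomial $\Delta_W|_E$. Its Newton polytope is $\mathcal N(W)\subset\R\times\R^O$, and we write its points as $e=(e_u,e_O)$.
\end{itemize}
Every sheet of $W|_E$ is injective on $\Lambda_0$, so its support contains at least $s$ elements of $O$.

\begin{definition}
For a vertex $e$ of $\mathcal N(W)$, put $\Phi_e=\im(g_u(e)-1)$. This space has dimension $e_u$. We call $e$ \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] Every sheet of $\Phi_e$ is free, and its support consists of $u$ and $s$ elements of $O$.
\item[(G2)] For $k\in O$, the eigenvalue $1$ of $g_k(e)$ is semisimple on $\Phi_e$.
\end{itemize}
\end{definition}

At a good vertex the eigenvalue $1$ of $g_u(e)$ is semisimple, and
\begin{equation}\label{eq:good}
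\sum_{k\in O}\rk\bigl((g_k(e)-1)|_{\Phi_e}\bigr)=s\,e_u .
\end{equation}
We will follow the vertices selected by a weight $(p,\omega)$ as $p$ increases from $0$ to $\infty$, and show that all of them are good.

\subsection{The first vertex}
\begin{lemma}\label{lem:start}
Suppose that $\omega\in\Q^O$ selects a vertex of the projection of $\mathcal N(W)$ to $\R^O$. For small $p>0$, the vertex $e$ selected by $(p,\omega)$ is good.
\end{lemma}
\begin{proof}
Extend $\omega$ by zero on $S$. The limit $W_\omega$ is extremal, and its polynomial is a monomial in $a_O$ times a polynomial in $a_S$. The operators $g_k(e)$, $k\in O$, are central in its monodromy group, so (G2) follows from Lemma \ref{lem:ext}(a). The operator $g_u(e)$ is the local monodromy of $W_\omega$ along $D$. By Lemma \ref{lem:ext}(b), its drop is the sum of the drops of the composition factors. It suffices to show that a factor with positive drop along $D$ has drop one and contributes a sheet as in (G1).

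Such a factor $W_1$ is the external product of an irreducible local system $W_2$ on $\C^S$ and a rank one local system on $(\C^*)^O$. Let $\gamma_O$ be the monodromy of the latter and $\tau$ its support. The variables of $\Delta_{W_1}$ are $S\cup\tau$. By Lemma \ref{lem:ext}(d), applied to the basis vectors indexed by $\tau$, the projection $\Lambda_0\otimes\Q\to\Q^\tau$ is surjective. It is injective because $\kappa$ is. So $\#\tau=s$, and $\delta(W_2)=(d-s)\rk W_2$.

The configuration $A_S=\{A_k:k\in S\}$ has rank $d-s$. Its torus is the image of $T$, and $W_2$ is homogeneous for it by Schur's lemma. Let $\gamma_S$ be a sheet of $W_2$, with support $\sigma$. Then $(\gamma_S,\gamma_O)$ is a sheet of $W_1$, so it is free and $\#\sigma=d-s$. The lattice $\Lambda$ embeds in $\Z^{\sigma\cup\tau}$ with finite index. Hence the cocharacter lattice of $A_S$ embeds in $\Z^\sigma$, and the character of $W_2$ is injective.

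Thus $W_2$ is full and extremal for $A_S$. By induction it is a translate of an $A_S$-hypergeometric local system. Since $h$ involves all variables in $S$, (H2) shows that $D$ is the translate of $\nabla_{A_S}$. By (H3), the drop is one, and the special eigenvalue is $\pm\prod_{k\in\sigma}\gamma_k$. This eigenvalue and the $\gamma_k$ with $k\in\tau$ are multiplicatively independent.
\end{proof}

\subsection{Crossing an edge}
\begin{lemma}\label{lem:edge}
Let $[e,e+v]$ be an edge of $\mathcal N(W)$ selected by a weight $(p,\omega)$ with $p>0$. Assume that $v_u<0$ and that $e$ is good.
\begin{itemize}
\item[(a)] We have $|v|\ge0$. If $|v|=0$, then $e+v$ is good.
\item[(b)] Each sheet at $e+v$ is a sheet at $e$, or agrees on the lattice $v^\perp$ with a sheet of $\Phi_e$.
\end{itemize}
\end{lemma}
\begin{proof}
In the limit of $W|_E$ along $(p,\omega)$, the operator $g_{u,\infty}$ is $g_u(e)$. By Lemma \ref{lem:add}(c), this limit splits as $W'\oplus W''$, where $W'$ has stalk $\Phi_e$. Every prime factor of the edge polynomial which is not a variable involves $u$. So $\Delta_{W''}$ is a monomial, and $W''$ has the same sheets at both ends. The loops in $v^\perp$ are central, so the sheets of $W'$ at the two ends have the same restrictions to $v^\perp$. This proves (b).

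Let $\gamma$ be a sheet of $\Phi_e$, with support $\{u\}\cup\tau$. We have $v_O\ne0$, since $pv_u+\langle\omega,v_O\rangle=0$. Also $v_O$ is orthogonal to $\Lambda_0$, which embeds in $\Z^\tau$ with finite index. Hence the support of $v$ is not contained in that of $\gamma$. It follows that $\gamma(v^\perp)$ has rank $s+1$. So every sheet $\gamma'$ of $W'$ at $e+v$ has an image of rank at least $s+1$.

The Newton polytope of $\Delta_{W'}$ is a segment $[f,f+v]$. By Lemma \ref{lem:add}(b) and \eqref{eq:good},
\[
|f+v|=\sum_{k\in\{u\}\cup O}\rk\bigl((g_k(e+v)-1)|_{W'}\bigr)\ge\sum_{\gamma'}\#\supp\gamma'\ge(s+1)e_u=|f| .
\]
If equality holds, each $\gamma'$ is free with support of size $s+1$, and the eigenvalue $1$ of each $g_k(e+v)$ is semisimple on $W'$. Since $\Phi_{e+v}\subset W'$, the vertex $e+v$ is then good.
\end{proof}

\subsection{Homogeneity of the edges}
We call $\omega\in\Q^O$ \emph{generic} if the following holds for every face $F$ of $\mathcal N(V)$ and of its projection to $\R^O$. The space of vectors $v$ parallel to $F$ with $v_u=0$ and $|v_O|=0$ is either zero or not orthogonal to $\omega$. This excludes finitely many proper subspaces.

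Fix a generic $\omega$, and consider the half-plane of weights $(p,\omega+t\one)$ with $p>0$. We draw $t$ horizontally and $p$ vertically. The half-plane is divided into \emph{chambers}, which select vertices of $\mathcal N(V)$, and \emph{walls}, which select edges. The map $e\mapsto(e_u,|e_O|)$ is injective on each selected face.

The wall of an edge with direction $v$ is vertical if $v_u=0$. Otherwise we take $v_u<0$, and the wall has slope
\[
\frac{dp}{dt}=\frac{|v_O|}{-v_u}.
\]
We also call this number the slope of the edge. It is at least $1$ exactly when $|v|\ge0$.

\begin{lemma}\label{lem:sweep}
Every non-vertical wall has slope $1$, and every chamber selects a good vertex.
\end{lemma}
\begin{proof}
Call a non-vertical wall \emph{bad} if its slope is not $1$. Lemmas \ref{lem:start} and \ref{lem:edge} give the following.
\begin{itemize}
\item[$(*)$] On a general vertical line, the chambers below the lowest bad wall select good vertices, and that wall has slope greater than $1$.
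\end{itemize}
So it suffices to show that there are no bad walls. Suppose there are. A wall extending to $t=-\infty$ has slope at most $0$, so by $(*)$ there is no such wall. The closure of the union of the bad walls therefore has leftmost points. Let $(p_0,t_0)$ be the lowest of them. A bad wall leaves this point to the right, and none leaves it to the left. Put $\omega_0=\omega+t_0\one$.

\smallskip
\emph{Case 1: $p_0>0$.} Let $F$ be the face selected by $(p_0,\omega_0)$, viewed in the $(e_u,|e_O|)$-plane. Its vertices with maximal $e_u$ are selected by the chambers just below $(p_0,t_0)$, so they are good by $(*)$. By Lemma \ref{lem:add}(c), the limit of $V|_E$ splits as $V'\oplus V''$. Accordingly $F=F'+F''$, where $e_u=0$ on $F''$.

By \eqref{eq:good}, the face of $F'$ with maximal $e_u$ is the single point $f=(m,sm)$, where $m=\rk V'$. The polygon $F'$ is not a point, since a non-vertical wall passes through $(p_0,t_0)$. Its two edges at $f$, which may coincide, are parallel to edges of $F$ starting at good vertices. By Lemma \ref{lem:edge}, both have slope at least $1$. The one with the larger slope corresponds to a wall leaving to the left, so its slope is $1$. Hence $F'$ is a segment of slope $1$, and no bad wall passes through $(p_0,t_0)$. This is a contradiction.

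\smallskip
\emph{Case 2: $p_0=0$.} Extend $\omega_0$ by zero on $S$. Near $(0,t_0)$ the walls are those of $V_{\omega_0}$. By Lemma \ref{lem:ext}(b), some composition factor $W$ of $V_{\omega_0}$ has a bad wall. The walls of $W$ are rays from $(0,t_0)$. None of them points to the left, since it would have negative slope and so be bad. Let $e^L$, $e^R$ and $e^\infty$ be the vertices of $\mathcal N(W)$ selected by
\[
t<t_0,\qquad t>t_0\text{ with }p\text{ small},\qquad t>t_0\text{ with }p\text{ large},
\]
respectively. By Lemma \ref{lem:start}, $e^L$ and $e^R$ are good. Put $m=e^R_u$ and $m_0=e^\infty_u=e^L_u$, so that $m>m_0$. We make three observations.

First, \emph{$\Delta_W$ involves at most $s+1$ variables from $O$.} Let $B$ be its set of variables. Since $m>0$, the polynomial $h$ divides a nonzero coefficient of $\Delta_W$ as a polynomial in $a_O$. So $S\subset B$. Since $\omega$ is generic, the projection of $\mathcal N(W)$ to $\R^O$ has dimension at most one. Thus $\Delta_W$ is homogeneous for all weights in a sublattice of $\Z^O$ of corank at most one. By Lemma \ref{lem:ext}(d), each of these weights agrees on $B$ with an element of $\Lambda_\Q$, and this element lies in $\Lambda_0\otimes\Q$ because $S\subset B$. Hence $\#(B\cap O)-1\le s$.

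Second, \emph{$e^\infty$ is good.} If $e^\infty\ne e^L$, they are joined by an edge along which $e_u$ is constant and $|e_O|$ decreases. In the limit along this edge, $g_u$ is central and $\im(g_u-1)$ is a direct summand. Its Newton polytope is a segment $[f,f']$ parallel to the edge, with $|f_O|=sm_0$ by \eqref{eq:good}. Each sheet has at least $s$ elements of $O$ in its support, so $|f'_O|\ge sm_0$. Therefore $f=f'$, and the summand has the same monodromy at both ends.

Third, \emph{$|e^\infty|\le|e^R|$.} We may compute the monodromies at $e^R$ and $e^\infty$ on two compact tori which differ only in the radius of the $u$-circle. Let $\Gamma$ be the monodromy group of a general $u$-disc bounded by the larger circle. Then $g_u(e^\infty)\in\Gamma$. For $k\in O$ we have $g_k(e^\infty)\in g_k(e^R)\Gamma$, since both come from lifts of the same general loop in $\C^O$.

By Lemma \ref{lem:add}(a), $\Gamma$ preserves $\Phi=\Phi_{e^R}$ and acts trivially on its complement $\ker(g_u(e^R)-1)$. Hence $\Phi_{e^\infty}\subset\Phi$, and
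\[
|e^\infty|-|e^R|=m_0+\sum_{k\in B\cap O}\rk\bigl((g_k(e^\infty)-1)|_\Phi\bigr)-(s+1)m .
\]
On the subspace $\Phi_{e^\infty}$, the ranks in the sum add up to $sm_0$. Passing to $\Phi$ raises each of the at most $s+1$ ranks by at most $m-m_0$. So the right side is at most $0$.

Now consider the edges leading from $e^R$ to $e^\infty$. The first has slope at least $1$ by Lemma \ref{lem:edge}, and the slopes increase by convexity. So $|v|\ge0$ for each of them. By the third observation they all have slope $1$. Thus $W$ has no bad wall, which is again a contradiction.
\end{proof}

\subsection{End of the proof}
Choose a generic $\omega$ with $\omega_i=-M$ and all other entries in $[0,1]$, where $M$ is large. Choose a general $t\in[0,1]$. As $p$ increases from $0$ to $\infty$, the weight $(p,\omega+t\one)$ selects a sequence of vertices $e^0,\ldots,e^n$ of $\mathcal N(V)$, joined by edges with $v_u<0$. They are all good by Lemma \ref{lem:sweep}.

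We claim that no $e^l$ has a sheet with $\gamma_u=\gamma_i=1$. This is clear whenever $e^l_i=\deg_{a_i}\Delta_V=r$, because $g_i(e^l)-1$ is then invertible. In particular it holds for $l=0$. Suppose that it holds for $e^{l-1}$, and put $v=e^l-e^{l-1}$.

If $v_i=0$, the edge is crossed at a value of $p$ bounded independently of $M$. Since $M$ is large, $e^l_i=r$, and the claim holds for $e^l$.

If $v_i\ne0$, suppose that $e^l$ has a sheet with $\gamma_u=\gamma_i=1$. It is not a sheet at $e^{l-1}$, so by Lemma \ref{lem:edge}(b) it agrees on $v^\perp$ with a sheet $\gamma'$ of $\Phi_{e^{l-1}}$. Then $(\gamma'_u)^{v_i}(\gamma'_i)^{-v_u}=1$. This is impossible, since $\gamma'$ is free and $\gamma'_u\ne1$. The claim follows.

The last vertex $e^n$ minimizes $e_u$ and, subject to this, maximizes $e_i$. Consider the torus of Proposition \ref{prop:key} as the variables in $O\setminus\{i\}$ vary. The conjugacy class of its pair of monodromies is constant on the connected open set where the coefficient of $u^{e^n_u}a_i^{e^n_i}$ in $\Delta_V|_E$ is nonzero. So this pair is conjugate to $(g_i(e^n),g_u(e^n))$, which has no joint eigenvalue $(1,1)$. This proves Proposition \ref{prop:key}.\qed

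\end{document}
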